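\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cnt}{\mathfrak{n}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\div}{\operatorname{div}}

\begin{document}
\title{The plasmonic eigenvalue problem for arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35P20, 31B10, 28A75, 47B10}
\keywords{Neumann--Poincar\'e operator, Weyl law, Reifenberg flatness, $\beta$-numbers, Willmore energy}

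\begin{abstract}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded open set which is the interior of its closure. We prove that the plasmons of $\Omega$ are complete, with eigenvalues $\eps_k\to1$, if and only if $\partial\Omega$ is asymptotically flat in the sense of Reifenberg. In that case $|\eps_k-1|$ is comparable, for large $k$, to the $k$-th largest dyadic flatness number of $\partial\Omega$, and $k^{1/(n-1)}|\eps_k-1|$ has a limit in $(0,\infty]$. The limit is finite if and only if the unit normal belongs to $W^{1,n-1}(\partial\Omega)$, and then a Weyl law holds separately for the eigenvalues above and below one. As a consequence we obtain the sharp rate of convergence for $C^{1,a}$ boundaries.
\end{abstract}

\maketitle
\tableofcontents

\section{Problem and results}

Let $n\geq3$ and $d=n-1$, and let $\Omega\subset\R^n$ be a non-empty bounded open set with boundary $\Gamma$. We assume only that $\Omega$ is the interior of its closure, which rules out slits and punctures. Let $\calD$ be the completion of $C_c^\infty(\R^n)$ for the scalar product $(u,v)=\int\nabla u\cdot\nabla v$, with norm $\|\cdot\|$, and put
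\[
\calH=\{u\in\calD:\ \Delta u=0\text{ in }\R^n\setminus\Gamma\}.
\]
A non-zero $u\in\calH$ is a \emph{plasmon} with \emph{plasmonic eigenvalue} $\eps\in[0,\infty]$ if
\begin{equation}\label{eq:plasmon}
\int_{\R^n\setminus\Omega}\nabla u\cdot\nabla v=\eps\int_\Omega\nabla u\cdot\nabla v\qquad\text{for all }v\in\calH .
\end{equation}
For $\eps=\infty$ this means that the integral over $\Omega$ vanishes. If $\Gamma$ is smooth, with outer unit normal $\nu$, then \eqref{eq:plasmon} is the weak form of the condition $\eps\,\partial_\nu u_-+\partial_\nu u_+=0$ on the interior and exterior normal derivatives. The plasmons are the eigenvectors of the self-adjoint contraction $K$ on $\calH$ defined by
\[
(Ku,v)=\int_{\R^n\setminus\Omega}\nabla u\cdot\nabla v-\int_\Omega\nabla u\cdot\nabla v ,
\]
and $\eps$ corresponds to the eigenvalue $t=(\eps-1)/(\eps+1)$. For a Lipschitz domain, $K/2$ is the Neumann--Poincar\'e operator in the energy space, see \cite{KPS}.

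Grieser \cite[Theorem 1]{Gri} proved for smooth $\Gamma$ that the plasmons are complete and that their eigenvalues converge to $1$. We determine for which $\Omega$ this is true, how fast the convergence is for each such $\Omega$, and when there is a Weyl law.

Let $s$ be the signed distance to $\Gamma$, negative in $\Omega$. Let $\calL$ be the set of affine functions $L$ with $|\nabla L|=1$; these are the signed distance functions of half-spaces. Let $\calQ$ be the family of closed dyadic cubes $Q$ of side $\ell_Q\le1$ which meet $\Gamma$, and put
\[
\beta(Q)=\ell_Q^{-1}\inf_{L\in\calL}\ \sup_{3Q}|s-L|,\qquad Q\in\calQ .
\]
This is a two-sided version of the $\beta$-numbers of P.~Jones \cite{PJ}. We call $\Omega$ \emph{asymptotically flat} if $\beta(Q)\to0$ as $\ell_Q\to0$. This is Reifenberg flatness with vanishing constant, including the usual separation property \cite{KT}. It holds for $C^1$ domains, and it does not imply that $\Gamma$ has finite area.

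\begin{theorem}[Completeness and convergence]\label{thm:compact}
The operator $K$ is compact, that is, $\calH$ has an orthonormal basis of plasmons whose eigenvalues converge to $1$, if and only if $\Omega$ is asymptotically flat.
\end{theorem}

In this case let $\beta_1\ge\beta_2\ge\dots$ be the decreasing rearrangement of $(\beta(Q))_{Q\in\calQ}$. List the non-zero eigenvalues $t_k=(\eps_k-1)/(\eps_k+1)$ of $K$, with multiplicity, so that $|t_1|\ge|t_2|\ge\dots$.

\begin{theorem}[Rate of convergence]\label{thm:rate}
Let $\Omega$ be asymptotically flat. Then $K$ has infinite rank, and there are constants $c,C>0$, depending on $\Omega$, such that
\[
c\,\beta_k\le\Big|\frac{\eps_k-1}{\eps_k+1}\Big|\le C\beta_k\qquad\text{for all }k\geq 1.
\]
Moreover, $k^{1/d}\beta_k\le Cm^{1/d}\beta_m$ whenever $k\le m$.
\end{theorem}

For example, $|\eps_k-1|=O(k^{-a/d})$ if $\Gamma$ is of class $C^{1,a}$, $0<a\le1$, and this is sharp; see Section \ref{subsec:holder}. The theorem is false for $n=2$; see Section \ref{subsec:ball}.

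If $\Omega$ has finite perimeter, let $\mu$ be the surface measure on the reduced boundary and $\nu$ the outer unit normal. We say that $\Omega$ has \emph{finite curvature} if it has finite perimeter and $\nu\in W^{1,d}(\mu)$ in the sense of Haj{\l}asz \cite{Haj}. This means that there is $g\in L^d(\mu)$ with
\begin{equation}\label{eq:hajlasz}
|\nu(x)-\nu(y)|\le|x-y|\,(g(x)+g(y))
\end{equation}
for all $x,y$ outside a $\mu$-null set. For a Lipschitz domain it says that the local graph functions are in $W^{2,d}$. We will see that finite curvature implies, at $\mu$-almost every $z$, an expansion
\begin{equation}\label{eq:taylor}
s(z+y)=\nu(z)\cdot y+\tfrac12W(z)y\cdot y+o(|y|^2),\qquad W=W^T,\quad W\nu=0,
\end{equation}
with $|W|\in L^d(\mu)$. Thus $W$ is the Weingarten map, with the sign that makes it non-negative for convex $\Omega$.

For $\tau>0$ let $N_\pm(\tau)$ be the number of plasmonic eigenvalues with $\pm(\eps-1)>\tau$. If $K$ is not compact, we mean by this the dimension of the corresponding spectral subspace of $K$.

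\begin{theorem}[Weyl law]\label{thm:weyl}
If $\Omega$ has finite curvature, then it is asymptotically flat and
\begin{equation}\label{eq:weyl}
\lim_{\tau\to0}\tau^dN_\pm(\tau)=C_\pm:=\frac1{d(2\pi)^d}\int_\Gamma\int_{\omega\perp\nu(z),\,|\omega|=1}\big(\tr W(z)-W(z)\omega\cdot\omega\big)_\pm^d\,d\omega\,d\mu(z),
\end{equation}
where $0<C_++C_-<\infty$. For every other $\Omega$ we have $\tau^d(N_+(\tau)+N_-(\tau))\to\infty$ as $\tau\to0$.
\end{theorem}

So whenever $K$ is compact, $k^{1/d}|\eps_k-1|$ tends to $(C_++C_-)^{1/d}$ or to $\infty$. For $n=3$, with principal curvatures $\kappa_1,\kappa_2$ and $H=(\kappa_1+\kappa_2)/2$, the constant is
\[
C_++C_-=\frac1{8\pi}\int_\Gamma(3H^2-\kappa_1\kappa_2)\,d\mu .
\]

\subsection*{Background and previous work}
For $n=3$, problem \eqref{eq:plasmon} describes the quasistatic resonances of a small metallic particle of permittivity $-\eps$. We refer to \cite{Gri} for the physics, and to \cite{KPS,BDT} for the variational formulation, which goes back to Poincar\'e.

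The closest earlier results concern $n=3$. Miyanishi \cite{Miy} proved the Weyl law for $N_++N_-$ on $C^{2,a}$ surfaces, and Miyanishi and Rozenblum \cite{MR} proved \eqref{eq:weyl} on $C^\infty$ surfaces. The formula for the constant is theirs. What is new in Theorem \ref{thm:weyl} is its exact range of validity. Ji, Kawagoe and Miyanishi \cite{JKM} recently improved the remainder for smooth surfaces of positive curvature under a non-periodicity condition; we do not discuss remainders. For $C^{1,a}$ surfaces, Fukushima, Kang and Miyanishi \cite{FKM} proved $|\eps_k-1|=o(k^{-a/2+\gamma})$ for every $\gamma>0$. They asked whether the exponent is optimal and whether $O(k^{-a/2})$ holds. Theorem \ref{thm:rate} answers both questions affirmatively.

Hofmann, Mitrea and Taylor \cite{HMT} proved compactness of the double layer potential on $L^p(\Gamma)$ for a class of domains with normal in VMO. Their converse assumes a priori regularity of $\Gamma$, and also compactness of certain commutators. In the plane, compactness and Schatten class properties in the energy space are understood through the Grunsky operator \cite{GJ,TT}, and Bishop \cite{Bis} characterized the Hilbert--Schmidt case by $\beta$-numbers.

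Our model is the theory of commutators of singular integrals with a function $f$ on $\R^d$. Their singular values are governed by the local oscillations of $f$ \cite{RS}, they are $O(k^{-1/d})$ exactly when $\nabla f\in L^d$ \cite{CST}, and then they obey a Weyl law \cite{FSZ}. We borrow from that theory Janson's device of expanding the reciprocal of a kernel in a Fourier series \cite{Jan}, and the testing on families of bumps of \cite{RS}. Estimating Neumann--Poincar\'e eigenvalues by a reflection is an idea of Ahlfors \cite{Ahl}, and the resulting Toeplitz forms are treated in the spirit of Luecking \cite{Lue}. The first step in the proof of Lemma \ref{lem:poincare} adapts Semmes' method of deriving Poincar\'e inequalities from degree and Stokes' theorem \cite{Sem}.

\section{Basic observations}\label{sec:basics}

We write $\delta=|s|$, and $\calM$ for the Hardy--Littlewood maximal operator. Constants $c,C$ may depend on $\Omega$ unless we say otherwise. Standard facts on sets of finite perimeter are in \cite{AFP}.

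\subsection{The energy space}
Let $\calD_0$ be the closure of $C_c^\infty(\R^n\setminus\Gamma)$ in $\calD$, so that $\calH=\calD_0^\perp$. Let $\Pi$ be the orthogonal projection onto $\calH$. Put $\sigma=1-2\cdot\one_\Omega$ and define $T$ on $\calD$ by $(Tu,v)=\int\sigma\nabla u\cdot\nabla v$. If $v\in\calD_0$ then, by density, $\one_\Omega v\in\calD_0$ with gradient $\one_\Omega\nabla v$, and $Tv=\sigma v\in\calD_0$. Hence $T$ commutes with $\Pi$, and if we extend $K$ by zero to $\calD_0$ then $K=T\Pi$.

Multiplication by $\chi\in C_c^\infty(\R^n)$ preserves $\calD_0$. By Sobolev's inequality its norm on $\calD$ is at most $C\|\chi\|_{C^1}$, for $\chi$ supported in a fixed compact set.

For an orthonormal system $(u_k)$ in $\calH$, the mean value property and Bessel's inequality give
\begin{equation}\label{eq:bessel}
\sum_k|\nabla u_k(x)|^2\le C\delta(x)^{-n},\qquad\sum_k|u_k(x)|^2\le C\delta(x)^{2-n}.
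\end{equation}
For a bounded scalar or symmetric matrix function $V$ on $\Omega$, let $\Op(V)$ be the operator on $\calH$ with quadratic form $\int_\Omega V\nabla u\cdot\nabla u$. By \eqref{eq:bessel},
\begin{equation}\label{eq:trace}
\tr\Op(V)\le C\int_\Omega V\delta^{-n}\qquad\text{for scalar }V\ge0 .
\end{equation}

\subsection{Flatness in measure}
For $x\in\R^n$ and $r>0$ put
\[
\beta(x,r)=r^{-1}\inf_{L\in\calL}\sup_{B(x,r)}|s-L|,\qquad
\alpha(x,r)=r^{-n}\inf_{L\in\calL}\big|(\Omega\triangle\{L<0\})\cap B(x,r)\big| .
\]
Both infima are attained, and $\alpha\le C\beta$. We add a subscript when $\Omega$ is replaced by another set. Asymptotic flatness means that $\sup_{x\in\Gamma}\beta(x,r)\to0$ as $r\to0$. It implies $|\Gamma|=0$, and
\begin{equation}\label{eq:alpha0}
\sup_{x\in\R^n}\alpha(x,r)\to0\qquad\text{as }r\to0 .
\end{equation}

\begin{lemma}\label{lem:alphabeta}
If \eqref{eq:alpha0} holds then, for all $x\in\Gamma$ and all small $r$,
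\begin{equation}\label{eq:alphabeta}
\beta(x,r)\le C\sum_{j\ge0}2^{-j}\sup_{y\in\Gamma\cap B(x,4r)}\alpha(y,2^{3-j}r).
\end{equation}
In particular, $\Omega$ is asymptotically flat.
\end{lemma}

\begin{proof}
We use the following elementary fact. Let $L,L'\in\calL$ and $|L(y)|\le\rho/2$, and let the half-spaces $\{L<0\}$ and $\{L'<0\}$ differ in $B(y,\rho)$ by a set of measure $a\rho^n$, with $a$ small. Then $|L-L'|\le Ca\rho$ on $B(y,\rho)$.

Let $L_{y,\rho}$ be a minimizer for $\alpha(y,\rho)$. We consider only radii so small that $\alpha\le\eta$ everywhere, where $\eta$ is a small dimensional constant.

We first show that $|L_{x,r}(x)|\le C\eta r$ for $x\in\Gamma$. There are points of $\Omega$ and of $\R^n\setminus\overline\Omega$ arbitrarily close to $x$. By continuity along the segment joining two such points, we find $y$ arbitrarily close to $x$ and $\rho=2^{-i}r$ such that $\Omega$ fills exactly half of $B(y,\rho)$. Then $|L_{y,\rho}(y)|\le C\eta\rho$. The fact above gives inductively
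\[
|L_{y,2^{j+1}\rho}(y)|\le|L_{y,2^j\rho}(y)|+C\eta2^j\rho ,
\]
so $|L_{y,r}(y)|\le C\eta r$. Thus $\Omega$ fills the fraction $\frac12+O(\eta)$ of $B(y,r)$. Letting $y\to x$ we get the same for $B(x,r)$, and the claim follows.

Now let $L=L_{x,8r}$ and $y\in\Gamma\cap B(x,4r)$. Apply the elementary fact to consecutive members of the sequence $L,L_{y,4r},L_{y,2r},\dots$. Since $L_{y,\rho}(y)\to0$ as $\rho\to0$, we obtain $|L(y)|\le\gamma r$, where $\gamma\le C\eta$ is the right side of \eqref{eq:alphabeta}. So the two components of $B(x,4r)\setminus\{|L|\le\gamma r\}$ do not meet $\Gamma$. As $\alpha(x,8r)\le\eta$, the one where $L<0$ lies in $\Omega$ and the other lies outside $\overline\Omega$. Hence $|s-L|\le3\gamma r$ on $B(x,r)$.
\end{proof}

Let $\Omega$ be asymptotically flat. For $Q\in\calQ$ fix $x_Q\in Q\cap\Gamma$ and put $\alpha(Q)=\alpha(x_Q,2\sqrt n\,\ell_Q)$. We call $Q$ \emph{small} if $\ell_Q$ is below a fixed threshold, which may be chosen as small as we need. Put
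\[
S_m=\beta_1+\dots+\beta_m .
\]
Then $S_m/m$ is non-increasing. We claim that
\begin{equation}\label{eq:Sm}
S_m\le C\sup\Big\{\sum_{Q\in\calS}\alpha(Q):\ \calS\text{ a family of at most $m$ small cubes}\Big\}.
\end{equation}
Indeed, for all but finitely many $Q$, \eqref{eq:alphabeta} gives $\beta(Q)\le C\sum_j2^{-j}\alpha(Q^j)$, where $Q^j$ is a small cube of side comparable to $2^{-j}\ell_Q$ within distance $C\ell_Q$ of $Q$. For each $j$ the map $Q\mapsto Q^j$ is at most $C$-to-one. The finitely many exceptions are absorbed in the constant, since $\alpha(Q)>0$ if $Q$ contains a point of $\Gamma$ farthest from the origin. This also shows that $\beta_1>0$.

\subsection{Oscillation of the normal}

\begin{lemma}\label{lem:excess}
Let $U$ be a set of finite perimeter, with surface measure $\mu$ and normal $\nu$, and let $|e|=1$. Then, with $C$ depending only on $n$,
\[
\alpha_U(x,r)\le Cr^{-d}\int_{B(x,\sqrt nr)}|\nu-e|\,d\mu,\qquad
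\mu(B(x,r))\le Cr^d+\int_{B(x,r)}|\nu-e|\,d\mu .
\]
\end{lemma}

\begin{proof}
The second inequality holds because $|\int_{B(x,r)}\nu\,d\mu|\le Cr^d$ by the divergence theorem.

For the first, let $x=0$ and $e=e_n$, and let $E$ be the integral of $|\nu-e|\,d\mu$ over the cube $(-r,r)^n$. Let $\theta(y_n)$ be the mean of $\one_U$ over the horizontal slice of this cube. Since $\nabla\one_U=-\nu\mu$, Poincar\'e's inequality on the slices gives $\int|\one_U-\theta|\le CrE$, and the positive variation of $\theta$ is at most $Cr^{-d}E$. So there is a non-increasing $\theta_1(y_n)$ with $\int|\one_U-\theta_1|\le CrE$. The set $H=\{\theta_1>\frac12\}$ is the intersection of the cube with a half-space, and $|\one_U-\one_H|\le2|\one_U-\theta_1|$.
\end{proof}

\section{Geometry of the flatness numbers}\label{sec:geometry}

In this section we prove that $k^{1/d}\beta_k$ is increasing up to a constant factor, and that it is bounded exactly when $\Omega$ has finite curvature.

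\subsection{A Poincar\'e inequality}
No bound on the area is assumed in the next lemma. This matters because we will apply it to smoothings of boundaries whose area may be infinite.

\begin{lemma}\label{lem:poincare}
There are $\eta,C>0$, depending only on $n$, with the following property. Let $U$ be a bounded open set with smooth boundary $\Sigma$, surface measure $\mu$, normal $\nu$ and Weingarten map $W$. Suppose that $\beta_U(y,\rho)\le\eta$ for all $y\in\Sigma$ and $\rho\le100r$. Then for each $x\in\Sigma$ there is a unit vector $e$ with
\[
\int_{B(x,r)}|\nu-e|\,d\mu\le Cr\int_{B(x,100r)}|W|\,d\mu .
\]
\end{lemma}

\begin{proof}
Let $r=1$. Let $\kappa$ be the restriction of $|W|\mu$ to $B(x,100)$, let $\gamma$ be its total mass, and put $\kappa^*(y)=\sup_{\rho>0}\rho^{-d}\kappa(B(y,\rho))$. We will use twice that the tangential derivatives $\partial_{ij}=\nu_i\partial_j-\nu_j\partial_i$ satisfy
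\begin{equation}\label{eq:stokes}
\int f_1\,\partial_{ij}f_2\,d\mu=-\int f_2\,\partial_{ij}f_1\,d\mu
\end{equation}
for Lipschitz functions $f_1,f_2$ on $\Sigma$.

\emph{Step 1.} We show that
\begin{equation}\label{eq:pointwise}
|\nu(y)-\nu(y')|\le C|y-y'|\,(\kappa^*(y)+\kappa^*(y')),\qquad y,y'\in\Sigma\cap B(x,3).
\end{equation}
Fix a smooth radial function $\varphi$ on $\R^d$, supported in the unit ball and with integral $1$. Fix $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. For $p=(y,\rho,e)$ with $|e|=1$, write $z-y=z'+z_ne$ with $z'\perp e$, and put
\[
X_p(z)=\rho^{-d}\varphi(z'/\rho)\chi(z_n/\rho)\,e,\qquad\bar\nu(p)=\int\nu\,(X_p\cdot\nu)\,d\mu .
\]
Along a smooth path $p(t)$, the fields $X=X_{p(t)}$ are moved by similarities, whose velocity field $V$ satisfies $|V|\le C(|\dot y|+|\dot\rho|+\rho|\dot e|)$ on $\supp X$. One checks separately for translations, dilations and rotations that
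\[
\partial_tX^i=\sum_j\partial_j(V^iX^j-V^jX^i)-V^i\div X .
\]
If $\div X=0$ on $\Sigma$, then \eqref{eq:stokes} gives $|\frac d{dt}\bar\nu(p(t))|\le C\int|V||X||W|\,d\mu$.

For $y\in\Sigma\cap B(x,3)$ and $\rho\le6$, let $e(y,\rho)$ be the gradient of a minimizer for $\beta_U(y,10\rho)$, and write $\bar\nu(y,\rho)=\bar\nu(y,\rho,e(y,\rho))$. Let $(y',\rho')$ be a second such pair, with $|y-y'|\le\rho$ and $\rho/2\le\rho'\le\rho$. Then $|e(y,\rho)-e(y',\rho')|\le C\eta$. Join the two triples by linear interpolation, normalizing the last entry. Along this path $\supp\div X\subset\{|z_n|\ge\rho/2\}\cap B(y,4\rho)$, and this set misses $\Sigma$ if $\eta$ is small. Hence
\[
|\bar\nu(y,\rho)-\bar\nu(y',\rho')|\le C\rho^{1-d}\kappa(B(y,4\rho))\le C\rho\,\kappa^*(y).
\]
For these triples $\int X_p\cdot\nu\,d\mu=\int_U\div X_p=1$. As $\Sigma$ is smooth, it follows that $\bar\nu(y,\rho)\to\nu(y)$ as $\rho\to0$. Summing over $\rho=2^{-j}|y-y'|$ gives \eqref{eq:pointwise}.

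\emph{Step 2.} Choose unit vectors $e_1,\dots,e_n$ within $\frac1{10}$ of $e(x,1)$ such that $\sum_i(v\cdot e_i)^2\ge c|v|^2$ for all $v$. Let $Z_i=\{|z'|<1,\ |z_n|<2\}$ be the cylinder with center $x$ and axis $e_i$. Then $\Sigma\cap Z_i\subset\{|z_n|<1\}$, and every segment of $Z_i$ parallel to the axis meets $\Sigma$.

Call $y\in\Sigma$ \emph{good} if $\kappa^*(y)\le C_1\gamma$. By Vitali's lemma, the other points are covered by balls whose radii satisfy $\sum\rho^d\le5^d/C_1$. Fix $C_1$ so large that, for each $i$, their projection covers at most half of the base of $Z_i$. Pick a good point $y_0\in\Sigma\cap Z_1$ and put $e=\nu(y_0)$.

Fix $i$. For $z'$ in the base of $Z_i$ put
\[
F(z')=\sum_{y\in\Sigma\cap Z_i\text{ over }z'}|\nu(y)\cdot e_i|\,|\nu(y)-e| .
\]
By the area formula, $\int F\psi\,dz'=\int_{Z_i}f\,\psi(z')\,\nu_n\,d\mu$, where $\nu_n=\nu\cdot e_i$ and $f=\nu_n|\nu-e|$. The tangential gradient of $f$ is at most $C|W|$. For a test function $\psi(z')$ and $j<n$ we have $\nu_n\partial_j\psi=\partial_{nj}\psi$. So \eqref{eq:stokes} shows that $F$ has total variation at most $C\gamma$.

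By Sard's theorem, almost every segment is transversal to $\Sigma$. Consider a transversal segment whose intersection points $y_1,\dots,y_m$, listed in order, are all good. The signs of $\nu(y_k)\cdot e_i$ alternate, so \eqref{eq:pointwise} gives
\[
\sum_k|\nu(y_k)\cdot e_i|\le1+\sum_{k<m}|\nu(y_k)-\nu(y_{k+1})|\le1+C\gamma,\qquad|\nu(y_k)-e|\le\min(2,C\gamma).
\]
Thus $F\le C\gamma$ on at least half of the base. Poincar\'e's inequality on the base now gives
\[
\int_{Z_i}(\nu\cdot e_i)^2|\nu-e|\,d\mu=\int F\,dz'\le C\gamma .
\]
Each $Z_i$ contains $B(x,1)$, so summing over $i$ proves the lemma.
\end{proof}

\subsection{Comparison of scales}\label{subsec:scales}
Let $\Omega$ be asymptotically flat and let $h$ be a small dyadic number. Let $s_h$ be the convolution of $s$ with a standard radial mollifier supported in $B(0,h/4)$, and put $\Omega_h=\{s_h<0\}$. Both $\partial\Omega_h$ and $\Omega\triangle\Omega_h$ lie in $\{\delta\le h/4\}$. If $Q\in\calQ$ has side $h$ and $L$ is a minimizer for $\beta(Q)$, then
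\[
|s_h-L|+h|\nabla(s_h-L)|+h^2|D^2s_h|\le C\beta(Q)h
\]
within distance $h/2$ of $Q$. So $\partial\Omega_h$ is smooth, and near $Q$ it is a graph of small slope. Its part within distance $h/4$ of $Q$ has area comparable to $h^d$ and curvature at most $C\beta(Q)/h$. The part of $\Omega\triangle\Omega_h$ within that distance has measure at most $C\beta(Q)h^n$ and lies in $\{\delta\le C\beta(Q)h\}$.

It follows that $\Omega_h$ satisfies the hypothesis of Lemma \ref{lem:poincare} whenever $h$ and $r$ are small. For $\rho\le h/20$ this is due to the graph property. For $\rho\ge h/20$ it holds because $\Omega_h$ agrees with $\Omega$ outside $\{\delta\le o(h)\}$.

Let $\mu_h,\nu_h$ be the surface measure and the normal of $\Omega_h$. Let $\calQ_h(x,r)$ be the set of cubes in $\calQ$ of side $h$ which meet $B(x,r)$. Apply Lemma \ref{lem:poincare}, with radius $2r$, at a point of $\partial\Omega_h$ next to $x$. We find $r_0>0$ such that for $x\in\Gamma$ and $h\le r\le r_0$ there is a unit vector $e$ with
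\begin{equation}\label{eq:P0}
\int_{B(x,r)}|\nu_h-e|\,d\mu_h\le Crh^{d-1}\sum_{Q\in\calQ_h(x,Cr)}\beta(Q).
\end{equation}
Combine this with Lemma \ref{lem:excess} for $\Omega_h$ and with the bounds on area and measure above. After decreasing $r_0$ we obtain, for the same $x,h,r$,
\begin{align}
\alpha(x,r)&\le C(h/r)^{d-1}\sum_{Q\in\calQ_h(x,Cr)}\beta(Q),\label{eq:P1}\\
\#\calQ_h(x,r)&\le C(r/h)^d+C(r/h)\sum_{Q\in\calQ_h(x,Cr)}\beta(Q).\label{eq:P2}
\end{align}

\begin{proposition}\label{prop:regular}
If $\Omega$ is asymptotically flat, then $S_m\le Cm\beta_m$ for all $m$, and $k^{1/d}\beta_k\le Cm^{1/d}\beta_m$ for $k\le m$.
\end{proposition}

\begin{proof}
Fix $k\geq1$ and $j\ge0$. For a family $\calS$ of at most $k$ small cubes, count the cubes in $\calQ$ which are $j$-th generation descendants of a member of $\calS$. Let $N$ be the maximum of this number over all $\calS$.

For any such $\calS$, the sets $\calQ_{2^{-j}\ell_Q}(x_Q,C\ell_Q)$, $Q\in\calS$, have bounded overlap. Their union consists of $j$-th generation descendants of at most $Ck$ small cubes, so it has at most $CN$ elements. Since $S_{CN}\le CS_N$, we get from \eqref{eq:Sm}, \eqref{eq:P1} and \eqref{eq:P2} that
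\[
S_k\le C2^{j(1-d)}S_N,\qquad N\le C_12^{jd}k+C_12^jS_N
\]
with some $C_1\ge1$. Put $m=2^{jd}k$. We claim that
\[
S_k/k\le C2^jS_m/m .
\]
If $N\le2C_1m$, this follows from the first inequality. Otherwise the second one gives $1\le2C_12^jS_N/N\le2C_12^jS_m/m$, and the claim follows from $S_k/k\le\beta_1$.

Since $S_m/m$ is non-increasing, we conclude that
\begin{equation}\label{eq:Sreg}
S_k\le C(k/m)^{1-1/d}S_m\qquad\text{for all }k\le m .
\end{equation}
For a large fixed integer $p$ this gives $2S_k\le S_{pk}\le S_k+pk\beta_k$. Hence $k\beta_k\le S_k\le pk\beta_k$, and the second assertion follows from \eqref{eq:Sreg}.
\end{proof}

\subsection{Domains of finite curvature}

\begin{proposition}\label{prop:curvature}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Omega$ has finite curvature.
\item[(b)] $\Omega$ is asymptotically flat and has finite perimeter, $cr^d\le\mu(B(z,r))\le Cr^d$ for $z\in\Gamma$ and $r\le1$, and there is $G\in L^d(\mu)$ with $\beta(z,r)\le G(z)r$ for all $z\in\Gamma$ and $r>0$.
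\item[(c)] $\Omega$ is asymptotically flat and $\beta_k=O(k^{-1/d})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We write $\calM_\mu$ for the maximal operator of $\mu$.

(a)$\Rightarrow$(b). Let $B$ be any ball of radius $r$ with $\mu(B)>0$. Choose $y_0\in B$, outside the exceptional set in \eqref{eq:hajlasz}, at which $g$ does not exceed its mean over $B$. With $e=\nu(y_0)$ we get
\[
\int_B|\nu-e|\,d\mu\le4r\int_Bg\,d\mu\le4r\,\mu(B)^{1-1/d}\|g\|_{L^d(B,\mu)} .
\]
Lemma \ref{lem:excess} gives first $\mu(B)\le Cr^d$, and then, for all $y\in\R^n$ and $\rho>0$,
\[
\alpha(y,\rho)\le C\rho^{1-d}\int_{B(y,\sqrt n\rho)}g\,d\mu\le C\|g\|_{L^d(B(y,\sqrt n\rho),\mu)} .
\]
So \eqref{eq:alpha0} holds, and $\Omega$ is asymptotically flat. The lower bound on $\mu$ follows from the relative isoperimetric inequality.

Let $q=2d/3>1$. For $z\in\Gamma$, $y\in B(z,4r)$ and $\rho\le8r$, H\"older's inequality gives
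\[
\alpha(y,\rho)\le C\rho^{-1/2}r^{3/2}\,(\calM_\mu g^q(z))^{1/q}.
\]
By \eqref{eq:alphabeta}, and since $\beta(z,r)\le2$, we may take $G=C+C(\calM_\mu g^q)^{1/q}$.

(b)$\Rightarrow$(c). We have $\beta(Q)\le CG(z)\ell_Q$ for $z\in\Gamma\cap3Q$, and $\mu(3Q)\ge c\ell_Q^d$. Hence
\[
\#\{Q:\beta(Q)>\tau\}\le C\int\sum_{j\geq0:\ 2^j<CG/\tau}2^{jd}\,d\mu\le C\tau^{-d}\int G^d\,d\mu .
\]

(c)$\Rightarrow$(a). Put $E_h=\sum_{\ell_Q=h}\beta(Q)^d$. At most $C2^{nJ}$ cubes in $\calQ$ have side at least $2^{-J}$, so $\sum_{j\le J}E_{2^{-j}}\le CJ$. Thus $E_h\le C$ along a sequence $h\to0$, to which we restrict ourselves.

Let $\Theta$ be the supremum of $(h/r)^d\#\calQ_h(x,r)$ over $x\in\Gamma$ and $h\le r\le r_0$. It is finite for each $h$, and by covering $\#\calQ_h(x,Cr)\le C\Theta(r/h)^d$. So \eqref{eq:P2} and H\"older's inequality give $\Theta\le C+C\Theta^{1-1/d}$, whence $\Theta\le C$. Therefore $\mu_h(B(x,r))\le Cr^d$ for $h\le r\le r_0$. Since $\one_{\Omega_h}\to\one_\Omega$ in $L^1$, the set $\Omega$ has finite perimeter, $\nu_h\mu_h\to\nu\mu$ weakly, and $\mu(B(x,r))\le Cr^d$. The lower bound on $\mu$ follows as before.

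The functions $g_h=h^{-1}\sum_{\ell_Q=h}\beta(Q)\one_{3Q}$ are bounded in $L^d(\mu)$, so a subsequence has a weak limit $g_0$. The right side of \eqref{eq:P0} is at most $Cr\int_{B(x,Cr)}g_h\,d\mu$. For fixed $x,r$ we may assume that the vectors $e$ in \eqref{eq:P0} converge. The function $v\mapsto\operatorname{dist}(v,\R_+e)$ is convex and homogeneous of degree one, and on unit vectors it lies between $\frac12|v-e|$ and $|v-e|$. Reshetnyak's lower semicontinuity theorem therefore gives a unit vector $e$ with
\[
\int_{B(x,r)}|\nu-e|\,d\mu\le Cr\int_{B(x,Cr)}g_0\,d\mu .
\]
Summing over dyadic radii at Lebesgue points of $\nu$, we obtain \eqref{eq:hajlasz} with $g=C+C\calM_\mu g_0$.
\end{proof}

\begin{lemma}\label{lem:taylor}
If $\Omega$ has finite curvature, then \eqref{eq:taylor} holds at $\mu$-almost every $z$, and $|W|\le CG$.
\end{lemma}

\begin{proof}
Let $z$ be a point of the reduced boundary. Comparing the minimizers for $\beta(z,r)$ and $\beta(z,r/2)$ and summing over dyadic $r$, we get
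\begin{equation}\label{eq:quad}
|s(z+y)-\nu(z)\cdot y|\le CG(z)|y|^2 .
\end{equation}
This gives $|W|\le CG$ once \eqref{eq:taylor} is known.

Fix $\lambda$ and let $F$ be the set of these points with $G\le\lambda$. For $z,z'\in F$, \eqref{eq:quad} implies $|\nu(z)\cdot(z'-z)|\le C\lambda|z-z'|^2$ and $|\nu(z)-\nu(z')|\le C\lambda|z-z'|$. Whitney's extension theorem gives $f\in C^{1,1}(\R^n)$ with $f=0$ and $\nabla f=\nu$ on $F$. So $F$ lies in a $C^{1,1}$ hypersurface $\Sigma$ whose normal on $F$ is $\nu$.

At $\mu$-almost every $z\in F$, the set $F$ has density one in $\Sigma$ and $\Sigma$ is twice differentiable. Take coordinates with $z=0$ and $\nu(z)=e_n$, and write $\Sigma$ as
\[
y_n=q(y')=-\tfrac12Wy'\cdot y'+o(|y'|^2).
\]
For $|y'|\le r$, the point $(y',q(y'))$ is at distance $o(r)$ from some $z'\in F$. Then \eqref{eq:quad} at $z'$ gives $s(y',q(y')+t)=t+o(r^2)$ for $t=O(r^2)$. In the rest of $B(0,r)$, the sign of $s$ is that of $t$, by \eqref{eq:quad} at $z$. So in $B(0,r)$ the set $\Omega$ lies between the two sets $\{y_n<-\frac12Wy'\cdot y'\pm o(r^2)\}$. Hence $s$ agrees up to $o(|y|^2)$ with the signed distance to the paraboloid, which is $y_n+\frac12Wy'\cdot y'+O(|y|^3)$.
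\end{proof}

\section{Estimates for plasmonic eigenvalues}\label{sec:estimates}

In this section we prove Theorems \ref{thm:compact} and \ref{thm:rate}. Until $K$ is known to have infinite rank, we put $t_k=0$ for $k$ beyond its rank.

\subsection{Reflection and the upper bound}
For $x\notin\Gamma$ put $b(x)=\beta(x,10\delta(x))$. This function is bounded. If $\Omega$ is asymptotically flat, it tends to $0$ uniformly as $\delta(x)\to0$.

\begin{proposition}\label{prop:reflection}
Let $\Omega$ be asymptotically flat. There are a collar $U=\{x\in\Omega:\delta(x)<r_1\}$ with $r_1<\frac1{40}$, a symmetric matrix function $A$ on $U$ with $|A|\le Cb$, and a trace class operator $R\ge0$ on $\calH$, such that
\begin{equation}\label{eq:toeplitz}
\Big|(Ku,u)-\int_UA\nabla u\cdot\nabla u\Big|\le C\int_Ub^2|\nabla u|^2+(Ru,u),\qquad u\in\calH .
\end{equation}
If \eqref{eq:taylor} holds at $z$, and $y\cdot\nu(z)<0$, then as $\tau\to0$
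\begin{equation}\label{eq:Alimit}
\tau^{-1}A(z+\tau y)\to|y\cdot\nu(z)|\,A_0(z),\qquad A_0=2(\tr W)I-4W .
\end{equation}
\end{proposition}

\begin{proof}
\emph{The reflection.} Take a Whitney partition of unity $(\chi_i)$ on $\R^n\setminus\Gamma$, subordinate to balls $B_i=B(y_i,\delta(y_i)/10)$ of bounded overlap. Let $p_i$ be the projection of $s$ in $L^2(B_i)$ onto the polynomials of degree at most two, and put $\phi=\sum\chi_ip_i$. For every polynomial $p$ of degree at most two,
\begin{equation}\label{eq:whitney}
\delta(y)^j|D^j(\phi-p)(y)|\le C\sup_{B(y,\delta(y)/2)}|s-p|,\qquad j=0,1,2 .
\end{equation}
On $\Omega_+=\R^n\setminus\overline\Omega$ define $\Phi(y)=y-2\phi(y)\nabla\phi(y)$. Then
\begin{equation}\label{eq:DPhi}
D\Phi=I-2\nabla\phi\otimes\nabla\phi-2\phi D^2\phi .
\end{equation}
By \eqref{eq:whitney}, with $p$ the minimizer for $b(y)$, we have uniformly as $\delta(y)\to0$
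\begin{equation}\label{eq:Phidist}
s(\Phi(y))=-(1+o(1))\,\delta(y),\qquad|\Phi(y)-y|=(2+o(1))\,\delta(y).
\end{equation}

Let $x\in\Omega$ be close to $\Gamma$. Let $L$ be the minimizer for $b(x)$, and let $\Phi_L$ be the reflection in $\{L=0\}$. On $B^*=B(\Phi_L(x),\delta(x)/2)$, \eqref{eq:whitney} gives
\[
|\Phi-\Phi_L|\le Cb(x)\delta(x),\qquad|D\Phi-D\Phi_L|\le Cb(x).
\]
By the contraction principle, $\Phi(y)=x$ has exactly one solution in $B^*$. Conversely, let $y\in\Omega_+$ be any solution close to $\Gamma$. Then $B(y,\delta(y)/2)\subset B(x,10\delta(x))$ by \eqref{eq:Phidist}. So $|x-\Phi_L(y)|\le Cb(x)\delta(x)$ by \eqref{eq:whitney}, and $y\in B^*$.

Thus, for small $r_1$, $\Phi$ is a diffeomorphism from $\{0<s<2r_1\}$ onto an open subset of $\Omega$ containing $U$, and $0.9\,\delta\le\delta\circ\Phi\le1.1\,\delta$. On $U$ put
\[
A=\frac{D\Phi\,D\Phi^T}{|\det D\Phi|}\circ\Phi^{-1}-I .
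\]
Since $D\Phi_L$ is orthogonal, $|A|\le Cb$.

\emph{Proof of \eqref{eq:toeplitz}.} Choose a smooth $\zeta$ equal to $1$ on $\{s\le3r_1/2\}$ and supported in $\{s<2r_1\}$. For $u\in\calH$ put $v=\zeta\cdot(u\circ\Phi)$ on $\Omega_+$, and $w=(v-u)\one_{\Omega_+}$. Then $\nabla w\in L^2(\Omega_+)$. The standard inequality
\[
|u(x)-u(y)|\le C|x-y|\,(\calM|\nabla u|(x)+\calM|\nabla u|(y))
\]
and \eqref{eq:Phidist} show that $w/\delta$ is square integrable near $\Gamma$. So $w\min(1,(j\delta-1)_+)$ converges in $\calD$ as $j\to\infty$, and $w\in\calD_0$. As $u\perp w$ and $|\Gamma|=0$,
\[
\int_{\R^n\setminus\Omega}|\nabla u|^2=\int_{\Omega_+}|\nabla v|^2-\|w\|^2 .
\]
Let $\Omega'=\{x\in\Omega:\delta(x)>r_1/5\}$. A change of variables gives
\[
\int_{\Omega_+}|\nabla v|^2=\int_\Omega|\nabla u|^2+\int_UA\nabla u\cdot\nabla u+O\big(\|u\|_{H^1(\Omega')}^2\big).
\]

To estimate $w$, let $f\in C_c^\infty(\Omega_+)$, so that $(w,f)=\int_{\Omega_+}\nabla v\cdot\nabla f$. Split $f=\zeta_1f+(1-\zeta_1)f$, where $\zeta_1$ is smooth, equal to $1$ on $\{s\le r_1/4\}$ and supported in $\{s<r_1/2\}$. The second part contributes $O(\|u\|_{H^1(\Omega')}\|f\|)$. For the first part put $\tilde f=(\zeta_1f)\circ\Phi^{-1}\in C_c^\infty(U)$, so that $\|\tilde f\|\le C\|f\|$. Since $u$ is harmonic, its contribution is
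\[
\int_U(I+A)\nabla u\cdot\nabla\tilde f=\int_UA\nabla u\cdot\nabla\tilde f .
\]
Hence $\|w\|^2\le C\int_Ub^2|\nabla u|^2+C\|u\|^2_{H^1(\Omega')}$. The form $\|u\|^2_{H^1(\Omega')}$ has finite trace on $\calH$ by \eqref{eq:bessel}. This proves \eqref{eq:toeplitz}.

\emph{Proof of \eqref{eq:Alimit}.} Let $y^*=\Phi^{-1}(z+\tau y)$ and $t=|y\cdot\nu|$. Then $|y^*-z|=O(\tau)$ and $s(y^*)=\tau t+o(\tau)$. Apply \eqref{eq:whitney} with the polynomial in \eqref{eq:taylor}. At $y^*$ we get
\[
\phi=\tau t+o(\tau),\qquad\nabla\phi=\nu+W(y^*-z)+o(\tau),\qquad D^2\phi=W+o(1).
\]
Since $W\nu=0$, we have $|\nabla\phi|=1+o(\tau)$. So \eqref{eq:DPhi} reads $D\Phi=P-2\tau tW+o(\tau)$, where $P$ is orthogonal and tends to $I-2\nu\otimes\nu$. Therefore $D\Phi\,D\Phi^T=I-4\tau tW+o(\tau)$ and $|\det D\Phi|=1-2\tau t\tr W+o(\tau)$.
\end{proof}

From now on $A$ and $b$ are set equal to zero outside $U$. If $\Omega$ is asymptotically flat, then \eqref{eq:toeplitz} gives
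\[
\pm K\le C\Op(b)+R .
\]
By \eqref{eq:trace}, $\Op(b)$ is a norm limit of trace class operators. So $K$ is compact, which is one half of Theorem \ref{thm:compact}.

Let $u_k$ be orthonormal eigenvectors for the non-zero $t_k$. Assign each $x\in U$, measurably, to a cube $Q\in\calQ$ which contains a nearest boundary point and has $20\delta(x)\le\ell_Q<40\delta(x)$. This splits $U$ into sets $U_Q$ on which $b\le C\beta(Q)$. The numbers $w_Q=\sum_{k\le m}\int_{U_Q}|\nabla u_k|^2$ satisfy $w_Q\le C$ by \eqref{eq:bessel}, and $\sum_Qw_Q\le m$. With Proposition \ref{prop:regular} we obtain
\begin{equation}\label{eq:upper}
m|t_m|\le\sum_{k\le m}|t_k|\le C\sum_Q\beta(Q)w_Q+\tr R\le CS_m\le Cm\beta_m .
\end{equation}
This is the upper bound in Theorem \ref{thm:rate}.

\subsection{Recovering hyperplanes from the operator}
For $\psi\in C_c^\infty(\R^n)$ define the affine function
\begin{equation}\label{eq:Lambda}
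\Lambda_\psi(x)=\int\one_\Omega(y)\div_y\big(\psi(y)(x-y)\big)\,dy .
\end{equation}
The next lemma says that its values on $\Gamma$ are controlled by $K$.

\begin{lemma}\label{lem:affine}
Let $\chi,\psi\in C_c^\infty(\R^n)$ have disjoint supports. There are $\chi_i,\psi_i\in C_c^\infty(\R^n)$, independent of $\Omega$, such that
\[
\chi\Lambda_\psi-\sum_i\chi_i\,K\psi_i\in\calD_0 .
\]
Here $\supp\psi_i\subset\supp\psi$ and $\|\psi_i\|_{C^1}\le1$, the $\chi_i$ are supported in a fixed compact set, and $\sum_i\|\chi_i\|_{C^1}<\infty$.
\end{lemma}

\begin{proof}
For $\varphi\in C_c^\infty(\R^n)$ we have $T\varphi=\varphi-2\Delta^{-1}\div(\one_\Omega\nabla\varphi)$. The field $(x-y)/|x-y|^n$ is divergence free for $y\ne x$. So for $x\notin\supp\varphi$,
\[
T\varphi(x)=c_n\int_\Omega\div_y\Big(\varphi(y)\frac{x-y}{|x-y|^n}\Big)\,dy,\qquad c_n=-2/|S^{n-1}| .
\]
Expand the smooth function $c_n^{-1}\chi(x)\psi(y)|x-y|^n$ in a Fourier series in $x$ on a large cube. Multiply the series by a cutoff in $x$ which equals $1$ on $\supp\chi$ and vanishes near $\supp\psi$. This writes the function as $\sum_i\chi_i(x)\psi_i(y)$ with the stated properties. Hence $\chi\Lambda_\psi=\sum_i\chi_iT\psi_i$. Finally, $T\psi_i-K\psi_i=T(1-\Pi)\psi_i\in\calD_0$.
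\end{proof}

\subsection{End of proof of Theorem \ref{thm:compact}}
Let $K$ be compact. By Lemma \ref{lem:alphabeta} it suffices to prove \eqref{eq:alpha0}. Let $x_j\in\R^n$ and $r_j\to0$, and put $\Omega_j=(\Omega-x_j)/r_j$. We mark the objects belonging to $\Omega_j$ by the index $j$. The operator $K_j$ is the conjugate of $K$ by a unitary rescaling, and these rescalings tend weakly to zero. So $K_j\to0$ strongly.

Passing to a subsequence, $\one_{\Omega_j}\to\theta$ weak-$*$ in $L^\infty$. We will show that $\theta$ is the indicator function of a half-space, of $\emptyset$ or of $\R^n$. The convergence then holds in $L^1_{\rm loc}$, so $\alpha(x_j,r_j)\to0$, as required.

\emph{Step 1: $\theta$ is constant on each side of some hyperplane.} If $v\in\calD_{0,j}$ has compact support, then $\int_{\Omega_j}\nabla v=\int\nabla(\one_{\Omega_j}v)=0$. So Lemma \ref{lem:affine} and dominated convergence give $\int_{\Omega_j}\nabla(\chi\Lambda_{\psi,j})\to0$. Let $\Lambda^\theta_\psi$ be given by \eqref{eq:Lambda} with $\theta$ in place of $\one_\Omega$. In the limit, $\Lambda_\psi^\theta\nabla\theta=0$ outside $\supp\psi$, in the sense of distributions.

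Let $x\in Z:=\supp\nabla\theta$. Then $\Lambda^\theta_\psi(x)=0$ for all $\psi$ vanishing near $x$. Since $\theta$ is bounded, a cutoff extends this to all $\psi$. Thus $(x-y)\cdot\nabla\theta(y)=0$ on $\R^n$. Subtracting, we get $(x-x')\cdot\nabla\theta=0$ for $x,x'\in Z$. So $\theta$ is invariant under translations by the linear span of $Z-Z$, and $Z$ is empty or an affine subspace. In the second case $Z$ is a hyperplane, because any other dimension would make $\theta$ constant.

\emph{Step 2: $\theta$ takes only the values $0$ and $1$.} Suppose that $\theta=a\in(0,1)$ on a ball $B$. Let $\psi\in C_c^\infty(B)$ and $v_j=(1-\Pi_j)\psi$. Both $v_j$ and $\one_{\Omega_j}v_j$ are bounded in $\calD$, so along a subsequence both converge in $L^2(B)$. If $v$ is the limit of $v_j$, then $\one_{\Omega_j}v$ converges in norm to its weak limit $av$. Taking norms gives $a\int_Bv^2=a^2\int_Bv^2$, so $v=0$ on $B$. Hence
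\[
\|v_j\|^2=(v_j,\psi)=-\int v_j\Delta\psi\to0,\qquad T_j\psi=K_j\psi+T_jv_j\to0\ \text{ in }\calD .
\]
That is, $\div(\sigma_j\nabla\psi)\to0$ in $H^{-1}(B)$. Take $\psi$ equal to each coordinate function on a smaller ball $B'$. Then $\nabla\sigma_j\to0$ in $H^{-1}(B')$. Ne\v{c}as' inequality $\|f-f_{B'}\|_{L^2(B')}\le C\|\nabla f\|_{H^{-1}(B')}$, where $f_{B'}$ is the mean, shows that the variance of $\sigma_j$ on $B'$ tends to zero. But $\sigma_j^2=1$, so the variance tends to $1-(1-2a)^2>0$. This contradiction completes the proof. \qed

\subsection{End of proof of Theorem \ref{thm:rate}}
It remains to prove the lower bound. Let $\Omega$ be asymptotically flat. For a small cube $Q$ put $B_Q=B(x_Q,11n\ell_Q)$ and
\[
[u]_Q=\ell_Q^{-n/2}\int_{B_Q}\big(|\nabla u|+\ell_Q^{-1}|u|\big).
\]
By Sobolev's inequality, $[u]_Q\le C\|u\|$.

\emph{Step 1: a local estimate.} Fix a radial $\psi\ge0$, $\psi\neq0$, supported in $\{10n<|y|<11n\}$. Fix $\chi$ equal to $1$ on $B(0,8n)$ and supported in $B(0,9n)$. With the functions from Lemma \ref{lem:affine} put $\psi_{i,Q}(y)=\ell_Q^{1-n/2}\psi_i((y-x_Q)/\ell_Q)$. We claim that
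\begin{equation}\label{eq:local}
\alpha(Q)\le C\sum_i\|\chi_i\|_{C^1}[K\psi_{i,Q}]_Q .
\end{equation}
Rescale so that $x_Q=0$ and $\ell_Q=1$. In $B_Q$ the function $s$ is uniformly close to $e\cdot y$ for some unit vector $e$. For the half-space $\{e\cdot y<0\}$, the function \eqref{eq:Lambda} equals $(e\cdot x)\int_{e^\perp}\psi$. So $|\nabla\Lambda_\psi|\ge c$, and $L=\Lambda_\psi/|\nabla\Lambda_\psi|\in\calL$ is close to $e\cdot x$. Rotate so that $\nabla L=e_n$. The cylinder $Z=\{|y'|<2n,\ |y_n|<2n\}$ then has its bottom in $\Omega$ and its top outside $\overline\Omega$.

Put $f=|\nabla\Lambda_\psi|^{-1}\sum_i\chi_iK\psi_i$, so that $\chi L-f\in\calD_0$. On almost every vertical segment of $Z$, the absolutely continuous representative of $L-f$ is a uniform limit of functions vanishing on $\Gamma$. So every point of $\Gamma$ on the segment over $y'$ satisfies
\[
|L|\le F(y'):=\sup_{|y_n|<2n}|f(y',y_n)|\le C\int_{-2n}^{2n}(|f|+|\partial_nf|)\,dy_n .
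\]
On this segment, therefore, $\Omega$ and $\{L<0\}$ differ only where $|L|\le F(y')$. Integrating over $y'$ gives \eqref{eq:local}.

\emph{Step 2: summation over cubes.} The sets $\{x\in B(x_Q,\ell_Q):\delta(x)>\ell_Q/4\}$ have measure at least $c\ell_Q^n$ and bounded overlap. So the maximal theorem gives, for $p>1$,
\begin{equation}\label{eq:carleson}
\sum_{Q\text{ small}}\ell_Q^n\Big(\ell_Q^{-n}\int_{B_Q}|F|\Big)^p\le C\int|F|^p .
\end{equation}
In particular $\sum_Q(\psi_{i,Q},u)^2\le C\|u\|^2$, uniformly in $i$.

We also use Lieb's inequality \cite{Lieb}: if $u_1,\dots,u_J$ are orthonormal in $\calD$, then $\varrho=\sum_{k\le J}u_k^2$ satisfies $\|\varrho\|_{L^{n/(n-2)}}\le CJ^{1-2/n}$.

Let $\calS$ be a family of at most $m$ small cubes, and let $J\le m$. Apply \eqref{eq:carleson} with $p=2$ to the gradients. Then apply H\"older's inequality in $Q$, and \eqref{eq:carleson} with $p=n/(n-2)$, to $\varrho$. This gives
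\[
\sum_{k\le J}\sum_{Q\in\calS}[u_k]_Q^2\le CJ+C\sum_{Q\in\calS}\ell_Q^{-2}\int_{B_Q}\varrho\le Cm^{2/n}J^{1-2/n}.
\]
Now let $u_k$ be the eigenvectors for the $t_k$. Fix $i$ and put $c_k=\sum_{Q\in\calS}|(\psi_{i,Q},u_k)|\,[u_k]_Q$. By the Cauchy--Schwarz inequality, $\sum_{k\le J}c_k\le Cm^{1/n}J^{1-1/n}$ for $J\le m$. Write $K\psi_{i,Q}$ as $\sum_{k\le m}t_k(\psi_{i,Q},u_k)u_k$ plus a remainder of norm at most $C|t_m|$. Summation by parts gives
\[
\sum_{Q\in\calS}[K\psi_{i,Q}]_Q\le\sum_{k\le m}c_k|t_k|+Cm|t_m|\le Cm^{1/n}\sum_{k\le m}k^{-1/n}|t_k| .
\]
Together with \eqref{eq:local} and \eqref{eq:Sm} this yields
\begin{equation}\label{eq:lower}
m\beta_m\le S_m\le Cm^{1/n}\sum_{j\le m}j^{-1/n}|t_j| .
\end{equation}

\emph{Step 3: individual eigenvalues.} Take $m=pk$ in \eqref{eq:lower}, with an integer $p$. For $j\le k$ use $|t_j|\le C\beta_j\le C(m/j)^{1/d}\beta_m$, which follows from \eqref{eq:upper} and Proposition \ref{prop:regular}. For $j>k$ use $|t_j|\le|t_k|$. Since $\frac1n+\frac1d\le\frac56$, we get
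\[
\beta_m\le Cp^{-1/6}\beta_m+C|t_k| ,
\]
with $C$ independent of $p$. For a large fixed $p$ this gives $|t_k|\ge c\beta_{pk}\ge c'\beta_k>0$, again by Proposition \ref{prop:regular}. \qed

\section{Asymptotics of plasmonic eigenvalues}\label{sec:weyl}

In this section we prove Theorem \ref{thm:weyl}.

\subsection{Procedure}
Suppose first that $\Omega$ does not have finite curvature. If it is not asymptotically flat, then $N_++N_-=\infty$ for small $\tau$, by Theorem \ref{thm:compact}. If it is, then $k^{1/d}\beta_k$ is unbounded by Proposition \ref{prop:curvature}. Theorem \ref{thm:rate} then shows that $k^{1/d}|t_k|\to\infty$. This proves the last statement of Theorem \ref{thm:weyl}.

From now on let $\Omega$ have finite curvature, and let $G$ be as in Proposition \ref{prop:curvature}. For a compact self-adjoint operator $P$, let $\cnt_\pm(\tau,P)$ be the number of eigenvalues of $\pm P$ above $\tau$. For $\xi\perp\nu(z)$ put
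\[
a(z,\xi)=\frac{|\xi|^2\tr W(z)-W(z)\xi\cdot\xi}{2|\xi|^3},
\]
and let $\operatorname{vol}$ denote the measure $(2\pi)^{-d}d\xi\,d\mu(z)$. In polar coordinates one finds $\operatorname{vol}\{\pm a>c\}=(2c)^{-d}C_\pm$. Since $\eps-1=2t/(1-t)$, we have to show that
\begin{equation}\label{eq:goal}
\tau^d\,\cnt_\pm(\tau,K)\to\operatorname{vol}\{\pm a>1\}.
\end{equation}
The inequality $C_++C_->0$ then follows because $|t_k|\ge ck^{-1/d}$ by Theorem \ref{thm:rate}.

We first replace $K$ by an operator whose symbol is $O(\tau)$ and lives at distance about $\tau$ from $\Gamma$. Then we compute the traces of its powers by blowing up at almost every boundary point.

\subsection{Truncation}
Let $\theta>0$ be small and $\lambda\ge1/\theta$. Choose a continuous $\chi:(0,\infty)\to[0,1]$ equal to $1$ on $[\lambda^{-2},\lambda]$ and supported in $[\lambda^{-2}/2,2\lambda]$. Put
\[
A_\tau=\chi(\delta/\tau)\min(1,\lambda\delta/|A|)\,A,\qquad K_\tau=\Op(A_\tau).
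\]
We have $|A-A_\tau|\le|A|$ everywhere. Where $|A|\le\lambda\delta$ and $\delta\le\lambda\tau$, either $A=A_\tau$ or $|A|\le\tau/\lambda$. So $|A-A_\tau|+b^2\le2\theta\tau+V$, where
\[
V=|A|\one_{\{|A|>\lambda\delta,\ |A|>\theta\tau\}}+|A|\one_{\{\delta>\lambda\tau\}}+b^2\one_{\{b^2>\theta\tau\}} .
\]

For $x\in U$, the set of $z\in\Gamma$ with $|x-z|\le2\delta(x)$ has $\mu$-measure at least $c\delta(x)^d$. For these $z$ we have $b(x)\le CG(z)\delta(x)$. By \eqref{eq:trace} and Fubini's theorem,
\[
\tr\Op(V)\le C\int_\Gamma\int_{|x-z|\le2\delta(x)}V(x)\,|x-z|^{-n-d}\,dx\,d\mu(z).
\]
Each of the three terms of $V$ is at most $CG(z)|x-z|$ there. In polar coordinates about $z$, it contributes at most $CG(z)\int t^{-d}dt$, taken over the radii $t$ at which it can be non-zero. Hence
\[
\tr\Op(V)\le C(\theta\tau)^{1-d}\int_{\{CG>\lambda\}}G^d\,d\mu+C(\lambda\tau)^{1-d}\int G\,d\mu+C(\theta\tau)^{(1-d)/2}\int G^d\,d\mu .
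\]

By \eqref{eq:toeplitz}, $\pm(K-K_\tau)\le C\theta\tau+C\Op(V)+R$. The operator $C\Op(V)+R$ is at most $\theta\tau$ on a subspace of codimension at most $D=(\theta\tau)^{-1}\tr(C\Op(V)+R)$. So the min-max principle gives
\begin{equation}\label{eq:sandwich}
\cnt_\pm((1+C\theta)\tau,K_\tau)-D\le\cnt_\pm(\tau,K)\le\cnt_\pm((1-C\theta)\tau,K_\tau)+D .
\end{equation}
Here $C$ is independent of $\theta,\lambda,\tau$, and for each $\theta$
\begin{equation}\label{eq:D}
\lim_{\lambda\to\infty}\limsup_{\tau\to0}\tau^dD=0 .
\end{equation}

\subsection{Calculation of traces}
Put
\[
a_\lambda(z,\xi)=a(z,\xi)\,\min(1,\lambda/|A_0(z)|)\,4|\xi|^2\int_0^\infty\chi(t)\,t\,e^{-2|\xi|t}\,dt .
\]
This function is bounded and decays exponentially in $\xi$, uniformly in $z$. It is $a$ times a factor in $[0,1]$ which tends to $1$ as $\lambda\to\infty$.

\begin{lemma}\label{lem:moments}
For fixed $\lambda$ and each integer $m\ge1$, we have $\tau^d\tr(K_\tau/\tau)^m\to\int a_\lambda^m\,d\operatorname{vol}$ as $\tau\to0$.
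\end{lemma}

\begin{proof}
Let $k_{x,i}\in\calH$ represent the functional $u\mapsto\partial_iu(x)$. Then $\tr(K_\tau/\tau)^m=\int J_\tau(x)\,dx$, where
\[
J_\tau(x)=\sum_{i,j}\tau^{-1}A_\tau^{ij}(x)\,\big((K_\tau/\tau)^{m-1}k_{x,i},k_{x,j}\big).
\]
We have $|A_\tau|\le2\lambda^2\tau$. By \eqref{eq:bessel}, $|J_\tau|\le C_{\lambda,m}\tau^{-n}$. Also, $J_\tau$ vanishes unless $\delta\le2\lambda\tau$.

\emph{Blow-up.} Fix a point $z$ of the reduced boundary at which \eqref{eq:taylor} holds, and write $\nu=\nu(z)$. The sets $\Omega^\tau=(\Omega-z)/\tau$ converge to $\Omega^0=\{y\cdot\nu<0\}$, in the sense that their signed distance functions converge locally uniformly. We claim that the corresponding projections $\Pi^\tau$ converge strongly to $\Pi^0$.

Let $u\in\calD$, and let $v$ be a weak limit point of $v_\tau=(1-\Pi^\tau)u$. Since $\one_{\Omega^\tau}v_\tau$ is bounded in $\calD$, we have $\one_{\Omega^0}v\in\calD$. So $v$ has trace zero on $\nu^\perp$. Also, $u-v$ is harmonic off $\nu^\perp$. Hence $v=(1-\Pi^0)u$. Finally $\|v_\tau\|^2=(v_\tau,u)\to\|v\|^2$, which proves the claim.

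Write $t=|y\cdot\nu|$. By \eqref{eq:Alimit}, the rescaled symbols $\tau^{-1}A_\tau(z+\tau y)$ converge boundedly, at each $y\notin\nu^\perp$, to
\[
A^0(y)=\one_{\Omega^0}(y)\,\chi(t)\,t\,\min(1,\lambda/|A_0(z)|)\,A_0(z).
\]
So the rescaled operators $K_\tau/\tau$, extended by zero to $\calD$, converge strongly to the operator $\Op(A^0)$ of the half-space. By the mean value property, the vector representing $u\mapsto\partial_iu(y)$ for $\Omega^\tau$ is $\Pi^\tau$ applied to a fixed element of $\calD$. It therefore converges in norm. Hence $\tau^nJ_\tau(z+\tau y)\to J^0_z(y)$, where $J^0_z$ is the corresponding density for $\Op(A^0)$.

For the half-space, the Fourier transform along $\nu^\perp$ identifies the complexification of $\calH$ unitarily with $L^2(d\xi)$, by means of the functions
\[
u_\xi(y)=(2\pi)^{-d/2}(2|\xi|)^{-1/2}e^{i\xi\cdot y-|\xi|t}.
\]
In $\Omega^0$ we have $\nabla u_\xi=\zeta u_\xi$ with $\zeta=i\xi+|\xi|\nu$, and $A_0\zeta\cdot\bar\zeta=8|\xi|^3a(z,\xi)$. So $\Op(A^0)$ is multiplication by $a_\lambda(z,\xi)$, and
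\[
J^0_z(y)=\int a_\lambda(z,\xi)^{m-1}A^0(y)\nabla u_\xi\cdot\overline{\nabla u_\xi}\,d\xi .
\]
In particular $J^0_z$ depends only on $y\cdot\nu$, and its integral over a normal line is $(2\pi)^{-d}\int a_\lambda(z,\xi)^m\,d\xi$.

\emph{Integration over $\Gamma$.} Let $\varphi\ge0$ be continuous, radial, compactly supported and equal to $1$ on $B(0,4\lambda)$. Put $w_\tau(x)=\tau^{-d}\int\varphi((x-z)/\tau)\,d\mu(z)$. Then $w_\tau\ge c$ on $\supp J_\tau$, and by Fubini's theorem
\[
\tau^d\int J_\tau\,dx=\int_\Gamma\int_{\R^n}\frac{\tau^nJ_\tau(z+\tau y)\,\varphi(y)}{w_\tau(z+\tau y)}\,dy\,d\mu(z).
\]
By De Giorgi's blow-up theorem, $w_\tau(z+\tau y)\to\int_{\nu^\perp}\varphi(y-y')\,dy'$. The integrand is bounded and has bounded support, so we may pass to the limit. In the limit, integrating $\varphi(y)$ over the directions in $\nu^\perp$ cancels the denominator. What remains is the integral of $J^0_z$ over a normal line, integrated against $d\mu(z)$.
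\end{proof}

\subsection{End of proof of Theorem \ref{thm:weyl}}
Fix $\lambda$. Give each eigenvalue $t$ of $K_\tau/\tau$ the mass $\tau^dt^2$. The resulting measures are supported in a fixed compact interval. By Lemma \ref{lem:moments} and Weierstrass' theorem, they converge weakly to the image of $a_\lambda^2\operatorname{vol}$ under $a_\lambda$. So for all but countably many $c>0$,
\[
\tau^d\,\cnt_\pm(c\tau,K_\tau)\to\operatorname{vol}\{\pm a_\lambda>c\}.
\]
As $\lambda\to\infty$ through the integers, the right side tends to $c^{-d}\operatorname{vol}\{\pm a>1\}$, by dominated convergence. Thus \eqref{eq:sandwich} and \eqref{eq:D} show that all limit points of $\tau^d\cnt_\pm(\tau,K)$ lie between $(1+C\theta)^{-d}\operatorname{vol}\{\pm a>1\}$ and $(1-C\theta)^{-d}\operatorname{vol}\{\pm a>1\}$. Letting $\theta\to0$ gives \eqref{eq:goal}. \qed

\section{Examples}\label{sec:examples}

\subsection{The ball}\label{subsec:ball}
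On the unit ball, the spherical harmonics of degree $l\geq1$ give plasmons with $\eps=1+(d-1)/l$. The harmonics of degree at most $l$ span a space of dimension $\sim2l^d/d!$. So $N_-=0$ and $\tau^dN_+(\tau)\to2(d-1)^d/d!$. This agrees with \eqref{eq:weyl}, since $\tr W-W\omega\cdot\omega=d-1$ and $|S^d||S^{d-1}|=2(2\pi)^d/(d-1)!$.

For the planar disk all these eigenvalues equal $1$, while $\beta_k$ is comparable to $1/k$. So the lower bound in Theorem \ref{thm:rate} requires $n\ge3$.

\subsection{H\"older continuous normals}\label{subsec:holder}
Let $\Gamma$ be of class $C^{1,a}$, $0<a\le1$. Then $\beta(Q)\le C\ell_Q^a$, and $O(h^{-d})$ cubes in $\calQ$ have side at least $h$. So $\beta_k\le Ck^{-a/d}$, and Theorem \ref{thm:rate} gives
\[
|\eps_k-1|=O(k^{-a/d}).
\]
For $a=1$ the Weyl law \eqref{eq:weyl} holds, so this rate is exact for every $C^{1,1}$ boundary.

For $a<1$, let $\Gamma$ be a $C^{1,a}$ boundary containing an open piece of the graph
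\[
x_n=f(x_1)=\sum_{j\ge1}p^{-j(1+a)}\cos(p^jx_1),
\]
where $p$ is a large integer. Take the second difference of $f$ with step $\pi p^{-j}$ at a point of $2\pi p^{-j}\mathbb Z$. The $j$-th term contributes $-4p^{-j(1+a)}$, and the other terms together contribute at most $C(p^{a-1}+p^{-1-a})p^{-j(1+a)}$ in absolute value. So for each large $j$ there are at least $cp^{jd}$ cubes with $\beta(Q)\ge cp^{-ja}$. By Theorem \ref{thm:rate}, $|\eps_k-1|$ is comparable to $k^{-a/d}$ for all large $k$.

\subsection{Two borderline boundaries}
Let $\Gamma$ be smooth except at the origin, near which it is the graph of $f(x')=x_1\sin\log\log(1/|x'|)$. This function is Lipschitz, and $|D^2f|\le C/(|x'|\log(1/|x'|))$, so $f\in W^{2,d}$ near $0$. Hence \eqref{eq:weyl} holds, although $\Gamma$ has no tangent plane at the origin.

In contrast, let $\Gamma$ be a $C^1$ boundary which near the origin is the graph of $|x_1|^{2-1/d}$. This function is locally in $W^{2,q}$ for every $q<d$, but not in $W^{2,d}$. So $\eps_k\to1$, and $k^{1/d}|\eps_k-1|\to\infty$.

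\end{document}
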